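\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\z}{\mathfrak z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}

\title[Liouville metrics on Carnot groups]{Liouville metrics on Carnot groups:\\ crossing estimates without symmetry and convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

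\begin{abstract}
We consider first passage percolation with weights $e^{\xi h_n}$ on a Carnot group, where $h_n$ approximates a left-invariant log-correlated Gaussian field. We prove that in the whole subcritical phase the renormalized distance converges in probability to a geodesic metric inducing the usual topology. The limit satisfies Weyl scaling and does not depend on the norm used to measure horizontal lengths. The main step is a Russo--Seymour--Welsh estimate which uses neither rotations, nor reflections, nor positive association.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Liouville first passage percolation (LFPP) is the distance $D_n$ with length element $e^{\xi h_n}ds$, where $\xi>0$ and $h_n$ is a log-correlated Gaussian field smoothed at scale $2^{-n}$. The analogous random measures can be constructed on very general spaces by Kahane's theory \cite{Ka}. Distances are much less well understood. In the plane, tightness of the renormalized distances was proved for small $\xi$ by Ding and Dunlap \cite{DD} and by Dub\'edat and Falconet \cite{DF}, and in the whole subcritical phase in \cite{DDDF}. Gwynne and Miller \cite{GM} then proved convergence, which defines the Liouville quantum gravity metric.

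\smallskip

These tightness proofs rest on a Russo--Seymour--Welsh (RSW) estimate: crossing a region in the hardest way costs at most a constant times as much as crossing it in the easiest way. The estimate is deduced from symmetry. It comes from lattice symmetries and positive association in \cite{DD}, and from approximate conformal invariance in \cite{DF,DDDF}. Gwynne and Miller asked for a theory beyond the plane \cite[Problem 7.19]{GM}. The best result in this direction is due to Ding, Gwynne and Zhuang \cite{DGZ}, who proved subcritical tightness on $\R^N$ for rotation invariant fields. Contreras Hip and Zhuang \cite{CZ} studied the subsequential limits. Both papers leave convergence open.

\smallskip

The model itself needs only translations, dilations and a notion of length. By a theorem of Le Donne \cite{LD1}, the locally compact geodesic spaces which are isometrically homogeneous and admit a dilation are exactly the Carnot groups with their sub-Finsler distances. So one can ask whether the Liouville metric exists on each of them. Symmetry cannot give an RSW estimate in this generality. In the Heisenberg group, no isometry exchanges a horizontal direction with the vertical one. The same difficulty appears on $\R^2$ for a field with an anisotropic kernel. A priori, distances in different directions could have different exponents, and then no normalization would give a metric.

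\smallskip

We prove that this does not happen, and that subcritical LFPP converges on every Carnot group of dimension at least two. The range of $\xi$ is optimal up to the critical case, which we do not treat. We know of no earlier tightness result on a non-abelian group, or for a general anisotropic kernel, for any $\xi>0$.

\smallskip

Here is the idea of the RSW estimate. Suppose that the ratio of hard to easy crossing lengths is unbounded, and look at the values of $n$ at which it breaks a record. The short displacements whose cost is negligible compared with a hard crossing then form a Lie subgroup $Z$, of some Hausdorff dimension $q\ge1$. A hard crossing can slide along cosets of $Z$ for free, so it can make each step at the lowest point of the field on a coset. An easy crossing is trapped in one coset, and it has to visit at least a one-dimensional part of it. Over $k$ scales, the first gains a factor $2^{-\xi\sqrt{2q}\,k}$, and the second gains at most $2^{-\xi\sqrt{2q-2}\,k}$. The ratio has therefore decreased, which is impossible at a record.

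\smallskip

Several tools come from earlier work. Chaining for diameters was used in \cite{DD,DF,DGZ}. Our variance bound is a Gaussian version of the Efron--Stein arguments of \cite{DD,DF,DDDF}, and a zero-one law for the vanishing of distances appears in \cite{DGZ}. That strong anisotropy can decrease under renormalization was shown for resistances on fractals by Barlow, Hattori, Hattori and Watanabe \cite{BHHW}. For convergence we follow the plan of Gwynne and Miller \cite{GM}: two limits are bi-Lipschitz equivalent, and the optimal constants can be improved by forcing geodesics through shortcuts. Our comparison of scaling constants is in the spirit of \cite{DG}. All of these steps are proved below.

\smallskip

Section 2 defines the model and Section 3 states the results. Section 4 compares different scales. The RSW estimate is proved in Section 5, tightness and Weyl scaling in Section 6, and convergence in Section 7. The appendix contains the Gaussian estimates and a topological lemma.

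\section{Definitions}

\subsection{Carnot groups}
We refer to \cite{LD2} for the facts in this subsection. Let $G$ be a simply connected Lie group of dimension $N\ge2$, with identity $e$, whose Lie algebra is $\mathfrak g=V_1\oplus\dots\oplus V_{\mathsf s}$, where $[V_1,V_i]=V_{i+1}$ and $V_{\mathsf s+1}=0$. The case $\mathsf s=1$ is $\R^N$. The exponential map is a diffeomorphism, and the dilation $\delta_r$ is the automorphism acting on $V_i$ by $r^i$.

A norm on $V_1$ defines a left-invariant Carnot--Carath\'eodory distance $d$. It is proper and geodesic, and $d(\delta_rx,\delta_ry)=r\,d(x,y)$. We write $|x|=d(e,x)$, denote open and closed balls by $B(x,r)$ and $\bar B(x,r)$, and omit the center when it is $e$. We normalize the Haar measure so that $B(x,r)$ has volume $r^\nu$, where $\nu=\sum_ii\dim V_i$. We have
\begin{equation}\label{ballbox}
|\exp(v_1+\dots+v_{\mathsf s})|\asymp\textstyle\sum_i\|v_i\|^{1/i},\qquad v_i\in V_i .
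\end{equation}
Hence $d(xz,x'z)\le Cd(x,x')^{1/\mathsf s}$ when $|z|\le2$ and $d(x,x')\le1$. So there are sets $\mathcal Y_k\subset B(3)$ with at most $2^{Ck}$ elements such that
\begin{equation}\label{net}
\text{each $x\in B(2)$ has an $x'\in\mathcal Y_k$ with $d(xz,x'z)\le2^{-k-1}$ for all $z\in B(2)$.}
\end{equation}
We also fix maximal $2^{-j}$-separated sets $\cX_j\subset G$. Projecting along dilations shows that spheres are homeomorphic to $S^{N-1}$. In particular spheres, annuli and complements of balls are connected.

\subsection{The field}
Let $\kappa$ be a smooth, compactly supported real function on $G$ with $\int\kappa^2=1$. It may change sign and need not have any symmetry. Up to a dilation, we can assume that it is supported in $B(1)$. Let $W$ be a white noise on $G\times(0,1)$, and set
$$
h_{m,n}(x)=\int_{2^{-n}}^{2^{-m}}\!\!\int_G\kappa\big(\delta_{1/t}(y^{-1}x)\big)\,t^{-\frac{\nu+1}2}\,W(dy,dt),\qquad h_n=h_{0,n}.
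$$
These fields are smooth, and $\Var h_{m,n}(x)=(n-m)\log2$. The value $h_{m,n}(x)$ depends only on the noise in $B(x,2^{-m})\times(2^{-n},2^{-m})$. If $\iota_{k,x}(z)=x\,\delta_{2^{-k}}z$, then $h_{k,n}\circ\iota_{k,x}$ has the law of $h_{n-k}$. We call this property \emph{scaling}. Note also that
\begin{equation}\label{cov}
|\Cov(h_{k,n}(x),h_{k,n}(y))|\le\textstyle\sum_{j\ge k}1_{d(x,y)<2^{1-j}} .
\end{equation}
Let $\mathcal F_k$ be generated by the noise on $\{t>2^{-k}\}$. If $g\in L^2$ has compact support in $G\times(0,1)$, then replacing $W$ by $W+g$ adds the same continuous function to $h_n$ for all large $n$. We denote this function by $\cK g$.

\subsection{Crossing lengths and definition of $Q$}
Let $ds$ be the length element of a norm on $V_1$, not necessarily the one defining $d$. For a $d$-rectifiable path $P$, set $\len_{m,n}(P)=\int_Pe^{\xi h_{m,n}}ds$. Let $D_{m,n}(x,y;U)$ be the infimum of this length over paths from $x$ to $y$ in $U$. We omit $U$ when $U=G$, and $m$ when $m=0$. The easy and hard crossing lengths are
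$$
L_n=D_n(\bar B(1),\partial B(2)),\qquad\Delta_n=\sup_{x,y\in\bar B(1)}D_n(x,y;B(2)).
$$
For a small $p\in(0,1/4)$, define the quantiles
$$
a_n=\min\{t:\Pro(L_n\le t)\ge p\},\qquad b_n=\min\{t:\Pro(\Delta_n\le t)\ge1-p\}.
$$
Our normalizing constant $\m_n$ is the solution of $\E[L_n/(L_n+\m_n)]=1/2$. We prove in Proposition \ref{super} that there is a number $Q=Q(\xi)\ge1/\xi-\sqrt{2\nu}$ such that
\begin{equation}\label{defQ}
\m_n=2^{-(1-\xi Q)n+o(n)} .
\end{equation}
All norms on $V_1$ are equivalent, so $Q$ does not depend on the choice of $ds$. As in \cite{DGZ}, we call $\xi$ \emph{subcritical} if $Q>\sqrt{2\nu}$. This holds in particular when $\xi<1/(2\sqrt{2\nu})$.

\subsection{Notation}
The constants $c,C>0$ may change from line to line. They may depend on $G,\kappa,\xi,p$, on the norms and on a fixed radius $R$, but never on $n$. Diameters refer to $d$ unless another metric is named. For a length metric $\rho$ and a continuous function $f$, we denote by $e^f\cdot\rho$ the length metric obtained by integrating $e^f$ against $\rho$-length.

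\section{Statement of main results}

The first result is the RSW estimate.

\begin{Th}\label{RSW}
Let $\xi$ be subcritical. For every small enough $p$, there is a constant $C$ such that $b_n\le Ca_n$ for all $n$.
\end{Th}

It implies that $D_n/\m_n$ is tight and that its limits are metrics (Proposition \ref{tight}). If $\kappa$ has nonzero mean, the whole sequence converges.

\begin{Th}\label{main}
Let $\xi$ be subcritical and assume that $\int\kappa\ne0$. Then $D_n/\m_n$ converges in probability, locally uniformly on $G\times G$, to a random metric $D$ with the following properties.
\begin{enumerate}
\item Almost surely $D$ is proper, geodesic and locally bi-H\"older equivalent to $d$.
\item $D$ does not depend on the norm defining $ds$.
\item If $f$ is continuous with compact support, the distances built from $h_n+f$, divided by $\m_n$, converge in probability to $e^{\xi f}\cdot D$.
\item For every $k$ we have $D=e^{\xi h_k}\cdot D^k$, where $D^k$ is independent of $\mathcal F_k$ and $D^k(\delta_{2^{-k}}\cdot,\delta_{2^{-k}}\cdot)$ has the law of $2^{-\xi Qk}D$.
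\end{enumerate}
\end{Th}

The model of \cite{DGZ} is the case where $G=\R^N$ and $\kappa$ is radial and nonnegative. The assumption on $\xi$ is needed, except possibly when $Q=\sqrt{2\nu}$:

\begin{Prop}\label{sharp}
If $Q<\sqrt{2\nu}$, then no deterministic rescaling of $D_n$ has a subsequence converging in law, locally uniformly, to a metric.
\end{Prop}

\section{Comparison between scales}

\subsection{A percolation estimate}

\begin{Lemma}\label{perco}
There is $p_0>0$ with the following property. Let $R\ge1$. Suppose that each $x\in\cX_j\cap B(R)$ is bad with probability at most $p_0$, and that this event is determined by the noise in $B(x,4\cdot2^{-j})\times(0,1)$. Then the union of the balls $\bar B(x,2^{-j})$ with $x$ bad has a component of diameter at least $\ell2^{-j}$ with probability at most $C(R2^j)^\nu e^{-\ell}$. Here $C$ does not depend on $R$.
\end{Lemma}

\begin{proof}
Such a component contains a chain of $i=\lceil\ell/2\rceil$ distinct bad points, with steps of size at most $2^{1-j}$. By volume comparison, there are at most $C(R2^j)^\nu C^i$ possible chains, and each contains $ci$ points whose states are independent. Choose $p_0$ with $Cp_0^c\le e^{-2}$.
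\end{proof}

From now on, $p$ is smaller than a sufficiently small multiple of $p_0$.

\subsection{Lower bounds}
Set $r_k=k^22^{-k}$.

\begin{Lemma}\label{lower}
For $1\le k\le n$, with probability at least $1-Ce^{-k}$,
\begin{equation}\label{eq:lower}
D_n(x,\partial B(x,r_k))\ge2^{-k}a_{n-k}\,e^{\xi h_k(x)-\xi k^{2/3}}\quad\text{for all }x\in B(R).
\end{equation}
\end{Lemma}

\begin{proof}
We may assume that $k$ is large. Call $y\in\cX_k\cap B(R+1)$ bad if the $D_{k,n}$-distance from $\bar B(y,2^{-k})$ to $\partial B(y,2^{1-k})$ is less than $2^{-k}a_{n-k}$. By scaling and Lemma \ref{perco}, we may assume that all bad components have diameter less than $r_k/2$. A path from $x$ to $\partial B(x,r_k)$ then meets a good ball before leaving $\bar B(x,r_k/2)$. So its $\len_{k,n}$-length inside $B(x,r_k)$ is at least $2^{-k}a_{n-k}$. We conclude by Lemma \ref{field}(2).
\end{proof}

\begin{Prop}\label{super}
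There is $k_0$ such that $a_n\ge e^{-Ck^{2/3}}a_ka_{n-k}$ for $k_0\le k\le n$. Moreover \eqref{defQ} holds, both for $\m_n$ and for $a_n$, with $Q\ge1/\xi-\sqrt{2\nu}$.
\end{Prop}

\begin{proof}
Take a path realizing $L_n$. Let $x_0$ be its starting point, and let $x_{i+1}$ be its first point after $x_i$ at distance $r_k$ from $x_i$. Let $x_I$ be the last point so defined. Join these points, and then the endpoint of the path, by $d$-geodesics. On the event of Lemma \ref{field}(2), this gives
$$
L_k\le Cr_k\sum_{i<I}e^{\xi h_k(x_i)+2\xi k^{2/3}} .
$$
Summing \eqref{eq:lower} over $i<I$, we get $L_n\ge e^{-Ck^{2/3}}a_{n-k}L_k$ with probability at least $1-Ce^{-k}$.

As a function of the noise, $\log L_k$ is $\xi\sqrt k$-Lipschitz. By Gaussian concentration, $\log a_k$ and $\log\m_k$ are both equal to $\E\log L_k+O(\sqrt k)$, and $L_k\ge e^{-k^{2/3}}a_k$ with probability tending to one. This proves the inequality.

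Iterating it gives $\liminf_nn^{-1}\log a_n\ge k^{-1}(\log a_k-Ck^{2/3})$ for each $k\ge k_0$, so $n^{-1}\log a_n$ has a limit. Since $|\log L_n|\le C+\xi\sup_{B(3)}|h_n|$, Lemma \ref{field}(1) shows that the limit is finite and gives the bound on $Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Along such a subsequence, the rescaled $L_n$ converges in law to a positive variable, so the normalizing constants are comparable to $\m_n$. Apply Lemma \ref{thin} to $Z=G$ and to the field $-h_n$, and then Lemma \ref{field}(2). With probability tending to one, some $x\in B(1)$ satisfies $D_n(x,\partial B(x,2^{-n}))\ge2^{-n+\xi(\sqrt{2\nu}-\eps)n}$. For small $\eps$ this is exponentially larger than $\m_n$, a contradiction.
\end{proof}

In the rest of Sections 4--7, $\xi$ is subcritical. We fix $\theta>1-\xi Q$ and $\alpha\in(0,1)$ with $\alpha<1-\theta-\xi\sqrt{2\nu}$. By Proposition \ref{super},
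\begin{equation}\label{areg}
a_{n-k}\le C2^{\theta k}a_n\qquad(k_0\le k\le n).
\end{equation}

\subsection{Upper bounds}

\begin{Prop}\label{chain}
Suppose that $n\ge k_0$ and $\beta>0$ satisfy
\begin{equation}\label{regular}
b_{n-j}\le2^{\theta j}\beta\qquad(k_0\le j\le n).
\end{equation}
For each $R$ there is a random variable $H\ge1$ such that any $x,y\in B(R)$ are joined by a path $P$ with
$$
\len_n(P)\le H\beta\,d(x,y)^\alpha,\qquad\operatorname{diam}P\le Hd(x,y)^\alpha .
$$
We have $\E H^c\le C$, uniformly in $n$ and $\beta$.
\end{Prop}

\begin{proof}
We first work at one scale, and then link the scales together.

\step1 For $k_0\le j\le n$, call $x\in\cX_j\cap B(3R+5)$ good if
\begin{equation}\label{gooddiam}
D_{j,n}(u,v;B(x,2^{1-j}))\le2^{-j}b_{n-j}\quad\text{for all }u,v\in\bar B(x,2^{-j}),
\end{equation}
and bad otherwise. Let $F_j$ be the union of the closed bad balls. Since $\Delta_0$ is deterministic, $F_n=\emptyset$, and we set $F_{n+1}=\emptyset$. Apply Lemma \ref{perco} to the points of $\cX_j$ which are bad or lie within $2^{1-j}$ of a bad point of $\cX_{j+1}$. We obtain a variable $T\ge1$ with an exponential tail such that, for every $j$, the components of $F_j\cup F_{j+1}$ have diameter at most $\ell_j:=(\nu j+T)2^{-j}$. Let $j_0\ge k_0$ be minimal such that $\ell_j\le1/100$ for all $j\ge j_0$. Then $2^{j_0}\le CT$.

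We use the notion of free point from Lemma \ref{topo}. Let $j_0\le j\le n$, and take two $F_j$-free points of $B(3R+1)$ at distance at most $10\ell_j$. By that lemma, they are linked by a chain of at most $C(\nu j+T)^\nu$ good balls, in which consecutive balls intersect. Let $S$ be the variable of Lemma \ref{field}(1) for a small $\eps$. By \eqref{regular}, the two points are joined by a path of diameter at most $C\ell_j$ and of length at most
\begin{equation}\label{onescale}
C(\nu j+T)^\nu2^{-j}b_{n-j}\,e^{\xi\sup_{B(3R+5)}h_j}\le CT^\nu e^{\xi S}2^{-\alpha j}\beta .
\end{equation}

\step2 Let $x,y\in B(3R)$ satisfy $2^{-k-1}<d(x,y)\le2^{-k}$ with $k\ge j_0$. Suppose first that $k\le n$. For $k\le j\le n$, choose $(F_j\cup F_{j+1})$-free points $x_j$ and $y_j$ within $2\ell_j$ of $x$ and $y$, with $x_n=x$ and $y_n=y$. Step 1 applies to $(x_j,x_{j+1})$ and $(y_j,y_{j+1})$ at scale $j+1$, and to $(x_k,y_k)$ at scale $k$. Summing \eqref{onescale} gives the required path, with constant $CT^\nu e^{\xi S}$.

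If $k>n$, use a $d$-geodesic. By \eqref{regular} with $j=n$, its length is at most $Ce^{\xi S}2^{n-k}2^{-\alpha n}\beta\le Ce^{\xi S}2^{-\alpha k}\beta$. Finally, for arbitrary $x,y\in B(R)$, cut a $d$-geodesic into $C2^{j_0}$ pieces. We can thus take $H=CT^{\nu+1}e^{\xi S}$.
\end{proof}

The same construction at the single scale $k$ crosses $B(2)\setminus B(1)$ through at most $C2^{\nu k}$ good balls, with probability tending to one as $k\to\infty$. So, if $k_0$ was chosen large enough,
\begin{equation}\label{crude}
a_n\le2^{Ck}b_{n-k}\qquad(k_0\le k\le n).
\end{equation}

\section{Russo--Seymour--Welsh estimate: proof of Theorem \ref{RSW}}

\subsection{A variance bound}
Assume \eqref{regular}. For nonempty compact sets $A,A',K\subset B(R-2)$, define
\begin{equation}\label{defX}
X_n(A,A',K)=\min\Big\{1,\ \inf_P\Big(\beta^{-1}\len_n(P)+\max_{z\in P}d(z,K)\Big)\Big\},
\end{equation}
where $P$ runs over the paths from $A$ to $A'$. The second term keeps paths near $K$ without creating a boundary. By Proposition \ref{chain}, if the three sets move by at most $\eps\le1$ in Hausdorff distance, then
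\begin{equation}\label{contX}
X_n\text{ changes by at most }CH\eps^\alpha .
\end{equation}

\begin{Lemma}\label{poincare}
Let $A\cap A'=\emptyset$ and $X=X_n(A,A',K)$. Then
$$
\Var\sqrt{1+\log(1/X)}\le C,\qquad\E\Var(X\mid\mathcal F_k)\le C2^{-ck}.
$$
\end{Lemma}

\begin{proof}
The variable $\log X$ is a $\xi$-Lipschitz function of $h_n|_{B(R)}$ for the uniform norm. So it has a gradient in the Cameron--Martin directions almost surely. The gradient vanishes on $\{X=1\}$.

On $\{X<1\}$, the infimum is attained by a path $P$, by compactness and lower semicontinuity of length. Let $\mu$ be the measure $\beta^{-1}e^{\xi h_n}ds$ on $P$. Its mass is at most $X$. The part of $P$ between its first and last visits to a ball $\bar B(z,\eps)$ can be replaced by the path of Proposition \ref{chain}. The new piece adds at most $H(2\eps)^\alpha$ to each of the two terms in \eqref{defX}. By minimality, $\mu(B(z,\eps))\le CH\eps^\alpha$.

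If $tf$ is added to $h_n$, testing with $P$ shows that the new value of $X$ is at most $X+\int(e^{t\xi f}-1)d\mu$. This holds for both signs of $t$, so the derivative in the direction $f$ is $\xi\int fd\mu$ whenever it exists. Let $\nabla_k$ be the gradient with respect to the noise on $\{t<2^{-k}\}$, for $k\le n$. By \eqref{cov},
$$
\|\nabla_kX\|^2=\xi^2\iint\Cov(h_{k,n}(x),h_{k,n}(y))\,\mu(dx)\mu(dy)\le CX\sum_{j\ge k}\min(X,H2^{-\alpha j}).
$$
The expectation of the right-hand side is at most $C2^{-ck}$. For $k=0$ we also get
$$
\|\nabla_0\log X\|^2\le C\big(1+\log H+\log(1/X)\big),
$$
so the squared gradient of $\sqrt{1+\log(1/X)}$ is at most $C(1+\log H)$. Both claims now follow from the Gaussian Poincar\'e inequality.
\end{proof}

\subsection{The subgroup of negligible displacements}
Suppose that Theorem \ref{RSW} fails. Then there is an infinite set $\cN$ along which $b_n/a_n\to\infty$ and
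\begin{equation}\label{record}
b_m/a_m\le b_n/a_n\qquad(m\le n,\ n\in\cN).
\end{equation}
By \eqref{areg} and \eqref{record}, condition \eqref{regular} holds for $n\in\cN$ with $\beta=Cb_n$. We use this value of $\beta$, and let $n\to\infty$ in $\cN$, until the end of the section.

Call a triple $(A,A',K)$ \emph{null} if $X_n(A,A',K)\to0$ in probability. Consider the countably many triples of closed balls with rational radii, centers in a countable dense set, and $A\cap A'=\emptyset$. After thinning $\cN$, the expectation of $\sqrt{1+\log(1/X_n)}$ converges in $[1,\infty]$ for each of them. By Lemma \ref{poincare},
\begin{equation}\label{dicho}
\text{each of these triples is either null, or such that $1/X_n$ is tight.}
\end{equation}

\begin{Prop}\label{subgroup}
There are a nonzero Lie subalgebra $\z\subset\mathfrak g$ and $r_*\in(0,1]$ such that, with $Z=\exp\z$, the following holds.
\begin{enumerate}
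\item For $x\in G$ and $V\in\z$, the triple $(x,\,x\exp V,\,x\exp([0,1]V))$ is null.
\item Fix $\eps>0$. With probability tending to one, every path which starts at a point $x\in\bar B(1)$, stays in $\bar B(x,r_*)$ and has $\len_n\le a_n$ stays within distance $\eps$ of $xZ$.
\end{enumerate}
\end{Prop}

\begin{proof}
The first two steps adapt the proof of Cartan's closed subgroup theorem.

\step1 Null triples $(x,y,K)$ are preserved by left translation, reversal, enlargement of $K$, and concatenation (taking the union of the sets $K$). By \eqref{contX} they are also preserved by limits. Let $\z$ be the set of $V$ such that $(e,\exp tV,\exp([0,t]V))$ is null for every $t>0$. It is stable under multiplication by real numbers, and (1) holds.

Let $S_r$ be the set of $z$ such that $(e,z,\bar B(r))$ is null. Call a sequence $(z_m)$ \emph{negligible} if $z_m\in S_{\eps_m}$ for some $\eps_m\to0$. Products of negligible sequences are negligible, and $(\exp V_m)$ is negligible if $V_m\in\z$ tends to $0$. Moreover,
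\begin{equation}\label{cartan}
\text{if $(\exp V_m)$ is negligible, $N_m\to\infty$ and $N_mV_m\to V$, then $V\in\z$.}
\end{equation}
To see this, concatenate $\lfloor tN_m\rfloor$ translates of $(e,\exp V_m,\bar B(\eps_m))$. The resulting null triples converge to $(e,\exp tV,\exp([0,t]V))$.

For $V,V'\in\z$, apply \eqref{cartan} to the product of $\exp(V/m)$ and $\exp(V'/m)$ with $N_m=m$, and to their commutator with $N_m=m^2$. We get $V+V'\in\z$ and $[V,V']\in\z$. Thus $\z$ is a subalgebra and $Z$ is a closed subgroup.

\step2 We claim that $S_{r_*}\subset Z$ for some $r_*\in(0,1]$. Otherwise there is a negligible sequence $z_m\notin Z$, which tends to $e$. Fix a linear complement $\z'$ of $\z$. For large $m$ we can write $z_m=\exp(V_m)\exp(U_m)$, where $V_m\in\z$ and $U_m\in\z'\setminus\{0\}$ tend to $0$. Then $\exp U_m=\exp(-V_m)z_m$ is negligible. By \eqref{cartan}, any limit point of $U_m/\|U_m\|$ lies in $\z\cap\z'$, which is absurd.

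\step3 Consider the compact set of pairs $(x,y)$ with $|x|\le1$, $d(x,y)\le r_*$ and $d(y,xZ)\ge\eps$. For such a pair, $(x,y,\bar B(x,r_*))$ is not null. Since limits of null triples are null, our countable family contains a triple $(A,A',K)$ which is not null and whose interiors contain $x$, $y$ and $\bar B(x,r_*)$ respectively. The same triple works for all nearby pairs, so finitely many triples suffice. For each of them, \eqref{dicho} gives $X_n>a_n/\beta$ with probability tending to one. This proves (2).

Finally, with probability at least $p$, some path as in (2) reaches $\partial B(x,r_*)$. Hence $Z\ne\{e\}$.
\end{proof}

Let $q\ge1$ be the dimension of $Z$ given by Lemma \ref{ahlfors}.

\subsection{Hard crossings}

\begin{Lemma}\label{hard}
Let $\eps>0$. For every large $k$, and then for every large $n\in\cN$, we have $b_n\le2^{-(\xi\sqrt{2q}-\eps)k}\,b_{n-k}$.
\end{Lemma}

\begin{proof}
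We first find a cheap ball on every coset, and then build paths which pay only inside such balls.

\step1 Fix $\eta\in(0,1)$. We claim that there are finite sets $T=T(k)\subset Z\cap B(\eta)$ such that the following has probability tending to one as $k\to\infty$, uniformly in $n\ge k$: for each $x\in B(2)$ there is $z\in T$ with
\begin{equation}\label{cheap}
D_n(xz,xzu;B(xz,3\cdot2^{-k}))\le2^{-k}\,2^{-(\xi\sqrt{2q}-\eps/2)k}\,b_{n-k}\quad\text{for all }|u|\le2^{-k-1}.
\end{equation}

Let $\zeta>0$ be small and $m=\lfloor\zeta k\rfloor$. The set $Z\cap B(\eta/2)$ contains an arc, so it contains $10\cdot2^{-m}$-separated points $z_1,\dots,z_J$ with $J\ge c_\eta2^m$. Let $T=\bigcup_lz_lT_{m,k}$, where $T_{m,k}$ comes from Lemma \ref{thin}.

Fix $x'\in\mathcal Y_k$. Call $l$ successful if the minimum of $h_{m,k}$ on $x'z_lT_{m,k}$ is at most $-(\sqrt{2q}-\zeta)(k-m)\log2$, and the point where it is attained satisfies \eqref{gooddiam} with $j=k$. Since $h_{k,n}$ is independent of $h_{m,k}$, this has probability at least $1/2$. Different values of $l$ are independent. So, except with probability $2^{Ck}2^{-J}$, every $x'\in\mathcal Y_k$ has a successful $l$. By Lemma \ref{field} we may also assume that $\sup_{B(5)}|h_m|\le C\zeta k$, and that $h_k$ varies by at most $k^{2/3}$ over distances up to $r_k$ in $B(5)$. For small $\zeta$, the claim follows from \eqref{net}.

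\step2 Choose $\omega\in(0,1/4)$ so that $H\beta\omega^\alpha\le b_n/8$ and $H\omega^\alpha\le1/4$ with probability at least $1-p/4$, for all $n\in\cN$. Fix a finite $\omega/2$-net of $\bar B(1)$. For each point of this net, fix a constant speed $d$-geodesic $\gamma:[0,1]\to G$ from $e$ to that point. Put $t_i=i2^{-k-1}$ and $u_i=\gamma(t_i)^{-1}\gamma(t_{i+1})$.

Start from $x_0=e$. Given $x_i$, choose $z_i\in T$ as in \eqref{cheap}, and make the three moves
$$
x_i\ \longrightarrow\ x_iz_i\ \longrightarrow\ x_iz_iu_i\ \longrightarrow\ x_{i+1}:=x_iz_iu_iz_i^{-1}.
$$

Let us check that $x_i$ stays close to $\gamma(t_i)$. Let $v=\gamma^{-1}\dot\gamma$. Then $x_i=\tilde\gamma(t_i)$, where $\tilde\gamma(0)=e$ and $\tilde\gamma^{-1}\dot{\tilde\gamma}=\mathrm{Ad}_{z_i}v$ on $[t_i,t_{i+1}]$. The left logarithmic derivative of $\tilde\gamma\gamma^{-1}$ is $\mathrm{Ad}_\gamma(\mathrm{Ad}_{z_i}v-v)$, which tends to $0$ uniformly as $\eta\to0$. So we can fix $\eta$, independently of $k$, such that $d(x_i,\gamma(t_i))\le\omega/2$ for all $i$ and all choices of the $z_i$. We also take $\eta$ so small that $\exp([-1,1]\log z)\subset B(1/8)$ when $|z|<\eta$.

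The middle moves cost at most $2\cdot2^{-(\xi\sqrt{2q}-\eps/2)k}b_{n-k}$ in total. For fixed $k$, the first and third moves belong to a finite deterministic list, and they are null by Proposition \ref{subgroup}(1). With probability tending to one as $n\to\infty$, they can be made inside $B(2)$ at a total cost of at most $b_n/8$. Every point of $\bar B(1)$ is within $\omega$ of the end of one of our paths, and Proposition \ref{chain} closes this gap. Hence, with probability greater than $1-p$,
$$
\Delta_n\le b_n/2+4\cdot2^{-(\xi\sqrt{2q}-\eps/2)k}\,b_{n-k}.
$$
The right-hand side is therefore at least $b_n$, which proves the lemma.
\end{proof}

\subsection{Easy crossings}

\begin{Lemma}\label{easy}
Let $\eps>0$. For every large $k$, and then for every large $n\in\cN$, we have $a_n\ge2^{-(\xi\sqrt{2q-2}+\eps)k}\,a_{n-k}$.
\end{Lemma}

\begin{proof}
We show that no coset has enough low points to carry a path.

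\step1 Let $\lambda=\sqrt{2q-2}+\eps/(2\xi)$ and $c_0=\lambda^2/2-(q-1)>0$. Let $m=\lfloor\zeta k\rfloor$, where $\zeta<c_0/(2q)$ is small. Let $T$ and $T'$ be maximal $2^{-k}$-separated and $2^{-m}$-separated subsets of $Z\cap B(2)$.

Fix $x'\in\mathcal Y_k$. Call $z\in T$ \emph{low} if $h_{m,k}(x'z)\le-\lambda k\log2$. This has probability at most $2^{-\lambda^2k/2}$. Call $w\in T'$ \emph{crowded} if $B(w,3\cdot2^{-m})$ contains more than $2^{k-m}/k^3$ low points. By Lemma \ref{ahlfors}, this ball contains at most $C2^{q(k-m)}$ points of $T$, and $|T'|\le C2^{qm}$. By Markov's inequality, $w$ is crowded with probability at most $Ck^32^{-c_0k}$.

Points at mutual distance at least $10\cdot2^{-m}$ are crowded independently. So the probability that there are $k$ crowded points separated in this way is at most
$$
(C2^{qm}k^32^{-c_0k})^k\le2^{-c_0k^2/3}
$$
for large $k$. With probability tending to one as $k\to\infty$, this happens for no $x'\in\mathcal Y_k$.

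\step2 Take $k$ large, and then $n$ large. With positive probability, all of the following hold: $L_n\le a_n$; the conclusion of Step 1; the bound $\sup_{B(6)}|h_m|\le C\zeta k$; the events of Lemmas \ref{lower} and \ref{field}(2); and the event of Proposition \ref{subgroup}(2) with precision $2^{-k}$.

We then have a path $P$ with $\len_n(P)\le a_n$, from a point $x\in\bar B(1)$ to $\partial B(x,r_*)$, which stays in $\bar B(x,r_*)$ and within $2^{-k}$ of $xZ$. Take $x'$ as in \eqref{net}. Every point of $P$ is within $3\cdot2^{-k}$ of $x'T$.

The path contains $c2^m>k$ points which are $20\cdot2^{-m}$-separated. By Step 1, one of them, $y$, is within $2\cdot2^{-m}$ of a point $x'w$ with $w$ not crowded. For $0\le i\le2^{k-m}/(4k^2)$, choose $y_i\in P$ with $d(y,y_i)=3ir_k$, and $z_i\in T$ with $d(y_i,x'z_i)\le3\cdot2^{-k}$. The points $z_i$ are distinct and lie in $B(w,3\cdot2^{-m})$, so at least half of them are not low. The balls $B(y_i,r_k)$ are disjoint, and $P$ joins the center of each one to its boundary. By \eqref{eq:lower},
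$$
a_n\ge\frac{2^{k-m}}{8k^2}\,2^{-k}a_{n-k}\,2^{-\xi\lambda k}\,e^{-C\zeta k-2\xi k^{2/3}} .
$$
This gives the result when $\zeta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RSW}]
Take $2\eps<\xi(\sqrt{2q}-\sqrt{2q-2})$. Lemmas \ref{hard} and \ref{easy} give $k$ and $n\in\cN$ such that $b_n/a_n<b_{n-k}/a_{n-k}$. This contradicts \eqref{record}.
\end{proof}

\section{Tightness and Weyl scaling}

\begin{Prop}\label{tight}
Every subsequence of $(D_n/\m_n)$ has a further subsequence which converges in probability, locally uniformly. Each limit $D$ is almost surely a proper geodesic metric. There is $\alpha'\ge1$ such that, for each $R$,
\begin{equation}\label{biholder}
H^{-1}d(x,y)^{\alpha'}\le D(x,y)\le Hd(x,y)^\alpha\qquad(x,y\in B(R)),
\end{equation}
where the random constants $H$ form a tight family as $D$ ranges over all limits.
\end{Prop}

\begin{proof}
We first prove tightness in law, and then improve it.

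\step1 By Theorem \ref{RSW} and \eqref{areg}, condition \eqref{regular} holds for all $n\ge k_0$ with $\beta=Ca_n$. Proposition \ref{chain} gives the tightness of $D_n/a_n$ and the upper bound in \eqref{biholder}.

By Theorem \ref{RSW} and \eqref{crude}, $a_{n-k}\ge2^{-Ck}a_n$. Lemmas \ref{lower} and \ref{field}(1) then show that, with probability at least $1-Ce^{-ck}$, we have $D_n(x,\partial B(x,r_k))\ge2^{-Ck}a_n$ for all $x\in B(R)$. The errors are summable in $k$, which gives the lower bound in \eqref{biholder}. In particular $\log(L_n/a_n)$ is tight, so $\m_n\asymp a_n$.

Next apply Lemma \ref{perco} with $j=0$, calling $x$ bad if $D_n(\bar B(x,1),\partial B(x,2))<a_n$. With probability at least $1-C/R$, the bad components in $B(3R)$ have diameter at most $C\log R$. On this event $D_n(B(R),\partial B(2R))\ge ca_nR/\log R$ for large $R$, with constants independent of $R$. So the limits are proper, and $D_n$-geodesics between points of a bounded set stay in a bounded set with probability close to one. Midpoints therefore pass to the limit, and the limits are geodesic.

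\step2 Fix $x\ne y$, and consider $X_n=X_n(x,y,\bar B(R))$ with $\beta=M\m_n$. For large $M$ and $R$, we have $X_n=D_n(x,y)/(M\m_n)$ with probability close to one, uniformly in $n$. For $n\ge k$, the variable $\E(X_n\mid\mathcal F_k)$ is a $\xi$-Lipschitz function of $h_k|_{\bar B(R+1)}$ with values in $[0,1]$. By the Arzel\`a--Ascoli theorem, these variables form a precompact set in $L^2$ for each $k$. By Lemma \ref{poincare}, $(X_n)$ is precompact in $L^2$. So $D_n(x,y)/\m_n$ is precompact in probability. We conclude by a diagonal extraction and equicontinuity.
\end{proof}

By \eqref{areg}, \eqref{crude} and Theorem \ref{RSW}, the ratio $\m_{n-k}/\m_n$ is bounded above and below for each fixed $k\ge k_0$, and hence for each fixed $k$. Proposition \ref{tight} also applies to $D_{k,n}$, by scaling. Given a limit $D$, we can thus extract further so that, for all $k$,
$$
D_{k,n}/\m_n\to D^k\ \text{ almost surely},\qquad2^{-k}\m_{n-k}/\m_n\to c_k\in(0,\infty).
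$$
We write $\sigma_{k,x}=c_k^{-1}D^k(\iota_{k,x}\cdot,\iota_{k,x}\cdot)$.

\begin{Lemma}\label{props}
These metrics have the following properties.
\begin{enumerate}
\item The law of $\sigma_{k,x}$ does not depend on $x$, and it is the law of a subsequential limit of $D_n/\m_n$.
\item The $D^k$-lengths of the paths in an open set $U$ are determined by the noise in $\{y:d(y,U)<2^{-k}\}\times(0,2^{-k})$.
\item Almost surely $D=e^{\xi h_k}\cdot D^k$. Theorem \ref{main}(3) holds along the subsequence. For $g\in L^2$ with compact support, $D(W+g)=e^{\xi\cK g}\cdot D(W)$ almost surely.
\end{enumerate}
\end{Lemma}

\begin{proof}
Scaling gives (1). For (2) we may take $U$ bounded. For $x,y\in U$, the minimum of $D_{k,n}(x,y)$ and $D_{k,n}(x,\partial U)$ is determined by the stated noise. This passes to the limit, and the limiting quantities determine lengths in $U$.

For (3), let $f$ be continuous. Suppose that length metrics $\rho_n$ and $e^f\cdot\rho_n$ converge locally uniformly to continuous length metrics $\rho$ and $\rho'$. For large $n$, almost minimizing paths between points close to $z$ stay close to $z$, for both metrics. Hence $\rho'(x,y)/\rho(x,y)\to e^{f(z)}$ as $x,y\to z$, and so $\rho'=e^f\cdot\rho$. This gives the first assertion. If $f$ is bounded, $e^{\xi f}\cdot D_n$ is uniformly bi-Lipschitz equivalent to $D_n$. So $e^{\xi f}\cdot D_n/\m_n$ is almost surely precompact along the subsequence, its limits are geodesic metrics, and the second assertion follows. The third is a special case, since the laws of $W+g$ and $W$ are equivalent.
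\end{proof}

\section{Uniqueness of the limit: proof of Theorem \ref{main}}

Let $D$ and $\tilde D$ be two subsequential limits built from the same noise, possibly with different norms. Objects attached to $\tilde D$ carry a tilde. We will show that $D=\tilde D$.

\subsection{Good annuli}
Let $\A=\{2<|z|<8\}$ and $\mathbb S=\{3\le|z|\le7\}$. Call a metric \emph{$M$-tame} if
\begin{itemize}
\item any $u,v\in\mathbb S$ are joined in $\A$ by a path of length at most $Md(u,v)^\alpha$;
\item every path $P\subset\A$ has length at least $M^{-1}(\operatorname{diam}P)^{\alpha'}$.
\end{itemize}
By \eqref{biholder} and the connectedness of $\mathbb S$, the probability that $\sigma_{k,x}$ is $M$-tame tends to one as $M\to\infty$, uniformly in $k$. Set
$$
w_{k,x}=c_ke^{\xi h_k(x)},\qquad\varphi_{k,x}=h_k\circ\iota_{k,x}-h_k(x).
$$
In the chart $\iota_{k,x}$, the metric $D/w_{k,x}$ is $e^{\xi\varphi_{k,x}}\cdot\sigma_{k,x}$. Call an event \emph{$(k,x)$-local} if it is determined by the noise in $\{y:1<2^kd(x,y)<9\}\times(0,2^{-k})$. Tameness of $\sigma_{k,x}$ is such an event.

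\begin{Lemma}\label{cover}
There are $p_1>0$ and $M_0$ with the following property. Let $J_K$ be a set of at least $K/3$ integers in $[K,2K]$. For $k\in J_K$ and $x\in\cX_{k+1}$, let $E_{k,x}$ be a $(k,x)$-local event of probability at least $1-p_1$. Call $(k,x)$ good if $E_{k,x}$ occurs and $\varphi_{k,x}$ is $M_0$-Lipschitz on $B(8)$. Then, with probability tending to one as $K\to\infty$, each point of $B(R)$ lies in a ball $\bar B(x,2^{-k})$ with $(k,x)$ good for at least $K/5$ values of $k$.
\end{Lemma}

\begin{proof}
Fix $y\in\cX_{2K+1}\cap B(R+1)$, and let $x_k\in\cX_{k+1}$ be closest to $y$. The events $E_{k,x_k}$ are independent when $k$ runs over a residue class modulo $5$. So at least $K/20$ of them fail with probability at most $2^{K+1}p_1^{K/100}$. This is less than $2^{-3\nu K}$ if $p_1$ is small.

Let $2^jY_j$ be the Lipschitz constant of $h_{j,j+1}$ on $B(y,9\cdot2^{-j})$. The $Y_j$ are i.i.d., with Gaussian tails by Fernique's theorem. The Lipschitz constant of $\varphi_{k,x_k}$ on $B(8)$ is at most $\sum_{j<k}2^{j-k}Y_j$. The sum of these bounds over $k\le2K$ is at most $\sum_{j<2K}Y_j$, which is at most $CK$ except with probability $2^{-3\nu K}$. If $M_0$ is large, fewer than $K/20$ of them then exceed $M_0$. A union bound over the $C4^{\nu K}$ points $y$ ends the proof.
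\end{proof}

Enlarge $M_0$ so that each $\varphi_{k,x}$ is $M_0$-Lipschitz on $B(8)$ with probability at least $1-p_1/4$. Fix $M$ so that every subsequential limit, for either norm, is $M$-tame with probability at least $1-p_1/4$. Put $M'=Me^{16\xi M_0}$. If $\sigma_{k,x}$ is $M$-tame and $\varphi_{k,x}$ is $2M_0$-Lipschitz on $B(8)$, then $D/w_{k,x}$ is $M'$-tame in the chart $\iota_{k,x}$.

\subsection{Bi-Lipschitz equivalence and shortcuts}

\begin{Lemma}\label{bilip}
There are deterministic constants $c_*,C_*\in(0,\infty)$ such that $c_*D\le\tilde D\le C_*D$ almost surely.
\end{Lemma}

\begin{proof}
Let $t_K$ be a median of the numbers $\tilde c_k/c_k$, $K\le k\le2K$, and let $t>\liminf t_K$. For infinitely many $K$, Lemma \ref{cover} applies with $J_K=\{k\in[K,2K]:\tilde c_k\le tc_k\}$, and with $E_{k,x}$ the event that $\sigma_{k,x}$ and $\tilde\sigma_{k,x}$ are $M$-tame.

Let $P$ be a path from $y$ to $y'$ in $B(R)$. On the event of that lemma, cut $P$ into pieces as follows. The starting point of piece $i$ lies in $\bar B(x_i,2^{-k_i})$ for some good $(k_i,x_i)$. The piece stops when it leaves $B_i=B(x_i,5\cdot2^{-k_i})$. Write $w_i=w_{k_i,x_i}$, and let the sums below run over the completed pieces. Each of these pieces has $D$-length at least $w_i/M'$.

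The balls $B_i$ cover $P$. Discard those contained in another one. Since spheres and complements of balls are connected, two remaining balls which intersect have intersecting boundaries. So the remaining spheres form a connected set, which passes within $10\cdot2^{-K}$ of both $y$ and $y'$. By tameness, $\partial B_i$ has $D$-diameter at most $Cw_i$, and the same holds with tildes. Hence, as $K\to\infty$,
\begin{equation}\label{spheres}
D(y,y')\le C\sum_iw_i+o(1),\qquad\tilde D(y,y')\le C\sum_i\tilde w_i+o(1).
\end{equation}

Taking for $P$ a $D$-geodesic, we get $\tilde D\le CtD$ almost surely, where $C$ does not depend on $t$. Since $\tilde D$ is a metric, $\liminf t_K>0$. Exchanging the roles of $D$ and $\tilde D$ gives $\limsup t_K<\infty$. Both inequalities follow.
\end{proof}

We take $c_*$ and $C_*$ optimal. Assume, for a contradiction, that $c_*<C_*$, and fix $c_*<C_1<C_2<C_3<C_*$. By Lemma \ref{props}(3), we also have $c_*D^k\le\tilde D^k\le C_*D^k$.

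A \emph{test pair} at $(k,x)$ is the image under $\iota_{k,x}$ of a pair $(u,v)$ with $|u|=4$ and $d(u,v)=\ell$. We fix $\ell\in(0,1)$ so small that the following holds whenever $\sigma_{k,x}$ is $M$-tame.
\begin{itemize}
\item The $D^k$-geodesics and $\tilde D^k$-geodesics of a test pair stay in $\iota_{k,x}(\A)$.
\item If $\varphi_{k,x}$ is $2M_0$-Lipschitz on $B(8)$, the ratios $\tilde D/D$ and $\tilde D^k/D^k$ of a test pair differ by a factor of at most $\min(C_2/C_1,C_3/C_2)$.
\end{itemize}
This is possible because, in the chart, the geodesics of all four metrics have diameter tending to $0$ with $\ell$, uniformly. Let $S_{k,x}$ be the event that $\sigma_{k,x}$ is $M$-tame and that some test pair satisfies $\tilde D^k\le C_2D^k$. It is $(k,x)$-local, and its probability $s_k$ does not depend on $x$.

\begin{Lemma}\label{shortcuts}
For all large $K$, we have $s_k>p_1/2$ for at least $2K/3$ values of $k\in[K,2K]$.
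\end{Lemma}

\begin{proof}
Suppose not. For infinitely many $K$, Lemma \ref{cover} applies to the events $\{\sigma_{k,x}\text{ is $M$-tame}\}\setminus S_{k,x}$. Cut a $\tilde D$-geodesic from $y$ to $y'$ as in the previous proof. Each completed piece contains a test pair, and this pair satisfies $\tilde D\ge C_1D$ and $D\ge cw_i$. On the rest of the geodesic we use $\tilde D\ge c_*D$. By the triangle inequality and the first bound in \eqref{spheres},
$$
\tilde D(y,y')\ge c_*D(y,y')+c(C_1-c_*)\sum_iw_i\ge(c_*+c')D(y,y')-o(1).
$$
Here $c'>0$ is deterministic and does not depend on $y,y'$. This contradicts the optimality of $c_*$.
\end{proof}

\subsection{Forcing a geodesic through a shortcut}
The next lemma is deterministic. It is the only place where we use $\int\kappa\ne0$.

\begin{Lemma}\label{force}
For each small enough $\ell'>0$, there are $c>0$ and a finite set $\mathcal G$ of functions in $L^2$, compactly supported in $\A\times(0,1)$, with the following property. Let $\rho,\tilde\rho$ be proper geodesic metrics inducing the topology of $G$, and let $y,y'\notin B(8)$. Assume that
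\begin{itemize}
\item $\rho$ is $M'$-tame and $c_*\rho\le\tilde\rho\le C_*\rho$;
\item $\tilde\rho(u,v)\le C_3\rho(u,v)$ for some $u,v$ with $\big||u|-4\big|\le1/4$ and $d(u,v)=\ell'$;
\item some $\rho$-geodesic from $y$ to $y'$ meets $\bar B(1)$.
\end{itemize}
Then there is $g\in\mathcal G$ such that $\rho'=e^{\xi\cK g}\cdot\rho$ and $\tilde\rho'=e^{\xi\cK g}\cdot\tilde\rho$ satisfy the following. We have $\rho'(y,y')\le\rho(y,y')$, and every $\rho'$-geodesic from $y$ to $y'$ has a subpath in $B(8)$ whose endpoints $u',v'$ satisfy
$$
C_*\rho'(u',v')-\tilde\rho'(u',v')\ge c .
$$
\end{Lemma}

\begin{proof}
We will lay two cheap wires leading to $u$ and $v$, and insulate them except at their ends.

Fix $s<1/(20M')$ so small that, for any $M'$-tame metric, a path of length at most $3s$ which meets $\mathbb S$ has diameter at most $1/8$. We require $\ell'\le1/8$ and $(C_*/c_*)M'\ell'^\alpha\le s$. Then $\rho(u,v)\ge\ell'^{\alpha'}/M'$. Let $\omega>0$ be very small compared with $s$ and with $(C_*-C_3)\ell'^{\alpha'}/M'$.

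\step1 We reduce the problem to a compact set of configurations. Let $\eta:[0,1]\to G$ be a constant speed $\tilde\rho$-geodesic from $u$ to $v$. Its $\rho$-length is at most $s$, so it lies in $\{||z|-4|\le3/8\}$. By tameness it is bi-H\"older, with uniform constants.

Let $u_0$ and $v_0$ be points of $\partial B(5)$ which are $\rho$-closest to $y$ and $y'$ respectively. Put $\lambda=\rho(y,u_0)+\rho(v_0,y')$. Since a geodesic enters $\bar B(1)$,
\begin{equation}\label{gain}
\rho(y,y')\ge\lambda+1/M',\qquad\text{hence}\qquad\rho(u_0,v_0)\ge1/M'.
\end{equation}
So $(\eta,u_0,v_0)$ lies in a fixed compact set of triples, each made of an injective path and two distinct points. It suffices to construct, for each triple in this set, one $g$ which works for all data whose triple is close enough to it.

\step2 We construct the wires. The arc $\eta$ has empty interior. Follow a coordinate segment from a point of $G\setminus\eta$ near $\eta(0)$ towards $\eta(0)$, and let $u^*$ be the first point of $\eta$ that it hits. Define $v^*$ near $\eta(1)$ in the same way. We can arrange that their parameters are within $\omega$ of $0$ and $1$. Let $\eta^*$ be the subarc from $u^*$ to $v^*$.

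By Alexander duality, the annulus $\{3<|z|<5\}$ is not disconnected by an arc which lies in it except possibly for one endpoint. Using this twice, we find disjoint arcs $\gamma_1$ from $u_0$ to $u^*$ and $\gamma_2$ from $v_0$ to $v^*$, whose other points lie in $\{3<|z|<5\}\setminus\eta^*$. We call $u_0,v_0$ the outer ends and $u^*,v^*$ the inner ends. Let $d_\gamma$ be the distance to $\gamma_1\cup\gamma_2$, and $d_0$ the distance to the set of four ends.

Choose $\eps<1/100$ with $M'(4\eps)^\alpha\le\omega$, $d(\gamma_1,\gamma_2)\ge10\eps$ and $\{d_\gamma\le2\eps\}\subset\mathbb S$. Choose $\tau<\eps/5$ so that $\{d_\gamma\le4\tau\}$ meets $\eta^*\cup\{|z|\ge5\}$ only inside $\{d_0<\eps\}$. Then take $\tau'$ much smaller than $\tau$, and finally $\Lambda$ large. There is a continuous function $f$ such that
\begin{gather*}
f=-\Lambda\ \text{ on }\{d_\gamma\le\tau'\},\qquad f\ge0\ \text{ on }\{d_\gamma\ge2\tau'\},\qquad f=0\ \text{ on }\{d_\gamma\ge4\tau\},\\
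f\le0\ \text{ on }\{d_\gamma\le\tau\}\cup\{d_0\le\eps\},\qquad f=\Lambda\ \text{ on }\{2\tau\le d_\gamma\le3\tau\}\cap\{d_0\ge2\eps\}.
\end{gather*}
In particular $f\le0$ near $\eta^*$ and on $\{|z|\ge5\}$. Set
$$
g(x,t)=\Big(t_0\int\kappa\Big)^{-1}f(x)\,t^{(1-\nu)/2}\,1_{t_0<t<2t_0}.
$$
Then $\cK g\to f$ uniformly as $t_0\to0$. Fix $t_0$ so that $\xi|\cK g-f|\le\omega$ and $\cK g$ is supported in $B(5+\eps)$.

Let $T_i$ be the closed $2\tau'$-neighborhood of $\gamma_i$. For any $M'$-tame $\rho$, our choices ensure two properties.
\begin{enumerate}
\item[(a)] \emph{Each $T_i$ has $\rho'$-diameter at most $\omega$.} Indeed, for small $\tau'$, each point of $T_i$ is joined to $\gamma_i$ inside $\{d_\gamma\le\tau\}$ by a path of $\rho$-length at most $M'(2\tau')^\alpha$. Two points of $\gamma_i$ are joined inside $\{d_\gamma\le\tau'\}$ by a chain of short geodesics, whose total $\rho$-length is bounded independently of $\Lambda$.
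\item[(b)] \emph{A path of $\rho'$-length at most $2s$ from $T_i$ to $\{d(\cdot,\gamma_i)\ge3\tau\}$ passes within $2\eps$ of an end of $\gamma_i$.} Otherwise it has a subpath of diameter at least $\tau$ on which $f=\Lambda$, and this subpath is too long.
\end{enumerate}

\step3 We now follow the geodesic. If the triple of the data is close to the one used in Step 2, its points $u_0,u^*$ still lie in $T_1$, its points $v_0,v^*$ still lie in $T_2$, and $f\le0$ on its arc $\eta^*$. Going from $y$ to $y'$ through $u_0$, $\eta^*$ and $v_0$, we get from (a) that
$$
\rho'(y,y')\le\lambda+s+O(\omega)<\rho(y,y').
$$

So a $\rho'$-geodesic from $y$ to $y'$ must meet $\bar B(5+\eps)$. Let $P$ be its part between its first point $a$ and its last point $b$ in this ball. The two other parts have total length at least $\lambda-2\omega$. Hence $P$ has $\rho'$-length at most $2s$. By \eqref{gain}, $\rho(a,b)\ge\rho(y,y')-\rho'(y,y')\ge1/M'-2s$.

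The portions of $P$ outside $T_1\cup T_2$ have total $\rho$-length at most $3s$, so $P$ meets $T_1\cup T_2$. Each of these portions has diameter at most $1/8$. By (b), the first and the last portions pass within $2\eps$ of an end of the wire they touch, and this must be the outer end. They cannot touch the same wire, since we would get $\rho(a,b)\le3s+\omega$.

Therefore some portion runs between $T_1$ and $T_2$. Call its endpoints $u'\in T_1$ and $v'\in T_2$. By (b), it passes within $2\eps$ of an end of each wire. These two ends are not both outer, by \eqref{gain}. An outer end and an inner end are too far apart. So both are inner, and
$$
\rho'(u',v')\ge\rho(u,v)-O(\omega).
$$
On the other hand, (a) and the arc $\eta^*$ give $\tilde\rho'(u',v')\le\tilde\rho(u,v)+O(\omega)$. Thus $C_*\rho'(u',v')-\tilde\rho'(u',v')\ge(C_*-C_3)\rho(u,v)-O(\omega)\ge c$.
\end{proof}

\subsection{Conclusion}

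\begin{proof}[Proof of Theorem \ref{main}]
We still assume that $c_*<C_*$. The first two steps lead to a contradiction.

\step1 We define the good annuli. Fix a large $m$, so that Lemma \ref{force} applies with $\ell'=2^{-m}\ell$. Let $J_K=\{k\in[K,2K]:s_{k+m}>p_1/2\}$. By Lemma \ref{shortcuts}, $|J_K|\ge K/3$ for large $K$. For $g\in\mathcal G$, let $g_{k,x}$ be its image under the scaling associated with $\iota_{k,x}$. It has the same $L^2$ norm as $g$, it is supported in $\iota_{k,x}(\A)\times(0,2^{-k})$, and $(\cK g_{k,x})\circ\iota_{k,x}=\cK g$.

Fix a maximal $20\cdot2^{-m}$-separated set $\Sigma\subset\partial B(4)$ and a large constant $\Gamma$. Let $E_{k,x}$ be the event that
\begin{itemize}
\item $\sigma_{k,x}$ is $M$-tame, and $|W(g_{k,x})|\le\Gamma$ for all $g\in\mathcal G$;
\item for some $x'\in\iota_{k,x}(\Sigma)$, the event $S_{k+m,x'}$ occurs and $h_{k,k+m}\circ\iota_{k+m,x'}$ is $M_0$-Lipschitz on $B(8)$.
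\end{itemize}
This event is $(k,x)$-local. The events $S_{k+m,x'}$ are independent of each other and of $h_{k,k+m}$. So for $k\in J_K$, the second condition fails with probability at most $(1-p_1/2)^{|\Sigma|}+p_1/4$. Taking first $m$ and then $\Gamma$ large, we get $\Pro(E_{k,x})\ge1-p_1$.

If $(k,x)$ is good in the sense of Lemma \ref{cover}, then $\varphi_{k+m,x'}$ is $2M_0$-Lipschitz on $B(8)$, so some test pair at $(k+m,x')$ satisfies $\tilde D\le C_3D$. Hence, in the chart $\iota_{k,x}$, the metrics $D/w_{k,x}$ and $\tilde D/w_{k,x}$ satisfy the first two assumptions of Lemma \ref{force}.

\step2 Fix $y\ne y'$. We consider only the pairs $(k,x)$ with $k\in J_K$, $x\in\cX_{k+1}$ and $y,y'\notin B(x,8\cdot2^{-k})$. Let $F_{k,x}$ be the event that $(k,x)$ is good and some $D$-geodesic from $y$ to $y'$ meets $\bar B(x,2^{-k})$. Let $F'_{k,x}$ be the event that every such geodesic has a subpath in $B(x,8\cdot2^{-k})$ whose endpoints satisfy $C_*D-\tilde D\ge cw_{k,x}$.

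Let $\Psi=1_{\mathcal A}1_{D(y,y')\le t}$, where $t<\infty$, $\mathcal A\in\mathcal F_j$ and $j\le K$. By Lemmas \ref{force} and \ref{props}(3), for almost every $W\in F_{k,x}$, one of the shifts $W+g_{k,x}$ lies in $F'_{k,x}$ and does not increase $D(y,y')$. These shifts change neither $w_{k,x}$ nor $1_{\mathcal A}$. Since $|W(g_{k,x})|\le\Gamma$ on $F_{k,x}$, the Cameron--Martin formula gives
\begin{equation}\label{CM}
\E[\Psi w_{k,x}1_{F_{k,x}}]\le\Big(\sum_{g\in\mathcal G}e^{\Gamma+\|g\|^2/2}\Big)\,\E[\Psi w_{k,x}1_{F'_{k,x}}].
\end{equation}

We now sum both sides. Let $P$ be a $D$-geodesic from $y$ to $y'$. If $(k,x)$ is good, the length of $P$ in $\bar B(x,2^{-k})$ is at most the $D$-diameter of $\partial B(x,5\cdot2^{-k})$, hence at most $Cw_{k,x}$. Integrate the conclusion of Lemma \ref{cover} along $P$, away from its endpoints. With probability tending to one as $K\to\infty$, we obtain
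\begin{equation}\label{sum1}
\sum_{k,x}w_{k,x}1_{F_{k,x}}\ge cKD(y,y').
\end{equation}

For fixed $k$, the balls $B(x,8\cdot2^{-k})$ split into a bounded number of families of disjoint balls. Within one family, the subpaths of $P$ given by the events $F'_{k,x}$ are disjoint. Complete them to a partition of $P$. Along this partition $D$ is additive, $\tilde D$ is subadditive, and $C_*D-\tilde D\ge0$ on each piece. Therefore
\begin{equation}\label{sum2}
\sum_{k,x}w_{k,x}1_{F'_{k,x}}\le CK\,\big(C_*D(y,y')-\tilde D(y,y')\big).
\end{equation}

Combine \eqref{CM}, \eqref{sum1} and \eqref{sum2}, divide by $K$, and let $K\to\infty$. We get
$$
\E[\Psi D(y,y')]\le C\,\E\big[\Psi\,\big(C_*D(y,y')-\tilde D(y,y')\big)\big],
$$
where $C$ does not depend on $y,y',t,j$ or $\mathcal A$. The metrics are measurable with respect to $\bigvee_j\mathcal F_j$. It follows that $\tilde D(y,y')\le(C_*-1/C)D(y,y')$ almost surely. By continuity this holds for all $y,y'$ at once, which contradicts the optimality of $C_*$.

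\step3 We have proved that $\tilde D=C_*D$. For both metrics, the distance $L$ from $\bar B(1)$ to $\partial B(2)$ satisfies $\E[L/(1+L)]=1/2$, so $C_*=1$. Together with Proposition \ref{tight} and Lemma \ref{props}, this gives the convergence and (1)--(3).

The metric $D^k=e^{-\xi h_k}\cdot D$ does not depend on the subsequence, and $\sigma_{k,e}$ has the law of $D$. So $c_k$ does not depend on the subsequence either. Thus $\m_{n-1}/\m_n$ converges, and by \eqref{defQ} its limit is $2^{1-\xi Q}$. Hence $c_k=2^{-\xi Qk}$, which proves (4).
\end{proof}

\section{Appendix}

\subsection{Supremum and oscillation of the field}

\begin{Lemma}\label{field}
Fix $R$ and $\eps>0$.
\begin{enumerate}
\item The variable $S=\sup_{k\ge0}\big(\sup_{B(R)}|h_k|-(\sqrt{2\nu}+\eps)k\log2\big)$ has an exponential tail.
\item With probability at least $1-Ce^{-k}$, we have $|h_k(x)-h_k(y)|\le k^{2/3}$ whenever $x\in B(R)$ and $d(x,y)\le r_k$.
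\end{enumerate}
\end{Lemma}

\begin{proof}
Integrating horizontal derivatives along a geodesic gives $\|\kappa(\cdot\,z)-\kappa\|_{L^2}\le C|z|$. Hence
$$
\E(h_k(x)-h_k(y))^2\le C\int_{2^{-k}}^1\min\big(1,d(x,y)^2t^{-2}\big)\frac{dt}t\le C\log\big(1+4^kd(x,y)^2\big).
$$
By Dudley's bound, the expected supremum of $h_k$ on a ball of radius $2^{-k}$ is bounded. The Borell--TIS inequality and a union bound give
$$
\Pro\Big(\sup_{B(R)}|h_k|>C+u\Big)\le C2^{\nu k}e^{-u^2/(2k\log2)} .
$$
Take $u=(\sqrt{2\nu}+\eps)k\log2+t$ and sum over $k$ to get (1).

On a ball of radius $2r_k$, the increments have variance $O(\log k)$, and Dudley's bound shows that the expected oscillation is $O(\log k)$. So the oscillation exceeds $k^{2/3}$ with probability at most $Ce^{-ck^{4/3}/\log k}$. A union bound over $C2^{\nu k}$ balls gives (2).
\end{proof}

\subsection{Low points on a subgroup}
Let $\z$ be a nonzero subalgebra of $\mathfrak g$ and let $Z=\exp\z$. We do not assume that $Z$ is stable under dilations.

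\begin{Lemma}\label{ahlfors}
There is an integer $q\ge1$ such that the Haar measure of $Z$ gives mass comparable to $t^q$ to $B(z,t)$, for $z\in Z$ and $t\le10$. If $Z=G$, then $q=\nu$.
\end{Lemma}

\begin{proof}
We may take $z=e$ and $t\le1$. The Haar measure is the image of Lebesgue measure on $\z$. Choose a basis $(e_l)$ of $\z$ adapted to the filtration $\z\cap(V_1\oplus\dots\oplus V_i)$, and let $i_l$ be the level at which $e_l$ appears. The $V_i$-components of the vectors with $i_l=i$ are linearly independent. By \eqref{ballbox} and a descending induction on $i$, the set $\{(u_l):|\exp\sum_lu_le_l|<t\}$ lies between two constant multiples of the box $\prod_l[-t^{i_l},t^{i_l}]$. So $q=\sum_li_l$.
\end{proof}

\begin{Lemma}\label{thin}
Let $\zeta>0$. There are finite sets $T_{m,k}\subset Z\cap B(2^{-m})$ such that, as $k\to\infty$ and uniformly in $0\le m\le k/2$,
$$
\Pro\Big(\min_{T_{m,k}}h_{m,k}\le-(\sqrt{2q}-\zeta)(k-m)\log2\Big)\to1 .
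$$
\end{Lemma}

\begin{proof}
Fix a large integer $M$. We build a tree in $Z$ rooted at $e$. Let $z$ be a vertex of generation $i$, and put $j=m+iM$. Its children are $b=\lfloor c2^{qM}\rfloor$ points of $Z\cap B(z,2^{-j-1})$ which are $4\cdot2^{-j-M}$-separated. Such points exist by Lemma \ref{ahlfors}. All descendants of $z$ lie in $B(z,2^{-j})$. Let $T_{m,k}$ be generation $I=\lfloor(k-m)/M\rfloor-1$.

Two points of $T_{m,k}$ whose last common ancestor is in generation $i$ are at distance at least $2\cdot2^{-m-(i+1)M}$. So the increment of $h_{m,k}$ between them has variance at least $2(I-i)M\log2$. This is the corresponding variance for a $b$-ary branching random walk with centered Gaussian steps of variance $M\log2$. The expected maximum of that walk is $(1+o(1))I\sqrt{2M\log2\,\log b}$, see \cite{Bi}. The Sudakov--Fernique inequality and Gaussian concentration give the result, once $M$ is large enough.
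\end{proof}

\subsection{Going around small obstacles}
Let $F$ be a finite union of closed balls. For a component $K$ of $F$, let $O_K$ be the unbounded component of $G\setminus K$. Call a point \emph{$F$-free} if it lies in $O_K$ for every $K$. If $F\subset F'$, then $F'$-free points are $F$-free.

\begin{Lemma}\label{topo}
Suppose that the components of $F$ have diameter at most $\ell$. Then every point is within $2\ell$ of a free point. Any two free points lie in a connected subset of the closure of $G\setminus F$ which stays within $\ell$ of a geodesic between them.
\end{Lemma}

\begin{proof}
Let $\hat K=G\setminus O_K$. Complements of balls are connected, so $\hat K\subset\bar B(z,\ell)$ for each $z\in K$. If $x$ is not free, choose $\hat K\ni x$ maximal for inclusion. For any other component $K'$ we have $K\subset O_{K'}$, since otherwise $\hat K\subsetneq\hat K'$. So the points of $O_K$ close to $K$ are free.

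For the second claim, recall that $\partial O_K$ is connected, because the sphere $S^N$ is unicoherent for $N\ge2$. Follow a geodesic from the first free point to the second. When it hits a component $K$, add $\partial O_K$ to the set built so far, and resume from the last visit of the geodesic to $K$. Before this hit, the set is connected, avoids $K$ and contains a free point. So the hitting point lies in $\partial O_K$. The last visit also lies in $\partial O_K$, since the endpoint is free. The process stops after finitely many steps and produces the required set.
\end{proof}

\end{document}
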